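\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{{\textup d}}
\newcommand{\BB}{{\mathfrak B}}
\newcommand{\PP}{{\mathfrak P}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}

\theoremstyle{plain}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
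\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Large deviations and a dynamical phase transition for the energy dissipation in the randomly forced Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time average of the energy dissipation for the 2D Navier--Stokes system on the torus with a non-degenerate Gaussian force, white in time. This observable is quadratic and lies outside the existing large deviation theory. We prove that it satisfies a full large deviation principle for every viscosity, and we find the exact threshold for its exponential moments. If the linear response to the noise is largest at a single pair of wave vectors, other than the lowest ones, there is a dynamical phase transition: the rate function is strictly convex up to a finite value and affine beyond it, with an explicit slope. Past the transition, the conditioned occupation measure does not depend on the prescribed dissipation, and the excess is spent in rare bursts of Kolmogorov flow of diverging amplitude. The Stokes system has no such transition. Its cause is the inviscid instability of Kolmogorov flow.
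\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
\label{s0}
This paper deals with large deviations of the energy dissipated by a randomly stirred two-dimensional fluid. Jak\v si\'c, Nersesyan, Pillet, and Shirikyan~\cite{JNPS18} proved the large deviation principle (LDP) for time averages of observables that grow more slowly than the energy. The dissipation and the injected power, whose fluctuations are much studied in physics~\cite{AFMP01,BC08}, are quadratic and do not meet this requirement. We prove the LDP for these two quantities and show that the nonlinear term produces a phase transition in their rate function.

Consider the Navier--Stokes system on the torus $\T^2=\R^2/2\pi\Z^2$:
\begin{equation}\label{0.1}
\dot u+(u\cdot\nabla)u-\nu\Delta u+\nabla p=\sum_{k\in\Z^2_*}b_k\dot\beta_k(t)e_k(x),\qquad \mathop{\rm div}u=0.
\end{equation}
Here $\Z_*^2=\Z^2\setminus\{0\}$, the $\beta_k$ are independent standard Brownian motions, and $e_k$, $e_{-k}$ are the $L^2$-normalised fields $k^\perp\cos(k\cdot x)$ and $k^\perp\sin(k\cdot x)$, taken in a fixed order. The phase space~$H$ is the closed span of the~$e_k$ in~$L^2$. The energy dissipated up to time~$t$ is
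$$
D_t=\nu\int_0^t\|\nabla u_s\|^2\,\dd s,
$$
and the mean dissipation rate is $\bar x=\frac12\sum_kb_k^2$. We set
\begin{equation}\label{0.2}
\theta_*=\min_{k\in\Z^2_*}\frac{\nu|k|^2}{2b_k^2}
\end{equation}
and denote by~$k_*$ a point where the minimum is attained. Thus $k_*$ is a mode that carries the most energy in the stationary regime of the linear Stokes system.

\begin{mtheorem}
Let $\nu>0$, let all $b_k$ be positive, and let $\sum_k|k|^2b_k^2<\infty$. There is a convex function $J:\R\to[0,+\infty]$ with compact level sets, finite exactly on $(0,\infty)$, such that
\begin{equation}\label{0.3}
-\inf_{\mathop{\rm int}\Gamma}J\le\liminf_{t\to\infty}\frac1t\log\IP\Bigl\{\frac{D_t}t\in\Gamma\Bigr\}
\le\limsup_{t\to\infty}\frac1t\log\IP\Bigl\{\frac{D_t}t\in\Gamma\Bigr\}\le-\inf_{\overline\Gamma}J
\end{equation}
for every Borel set $\Gamma\subset\R$. This holds for any deterministic initial condition in~$H$ and for the stationary solution.

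Suppose also that the minimum in~\eqref{0.2} is not attained outside $\{k_*,-k_*\}$ and that $|k_*|>1$. Then there is a finite number $x_*>\bar x$ such that $J$ is strictly convex on $(0,x_*]$ and
\begin{equation}\label{0.4}
J(x)=J(x_*)+\theta_*(x-x_*)\qquad\mbox{for all $x\ge x_*$}.
\end{equation}
\end{mtheorem}

There is no restriction on the Reynolds number, and the coefficients~$b_k$ may decay arbitrarily fast. Uniqueness of the minimising pair holds for an open dense set of sequences~$\{b_k\}$. Theorem~\ref{t3} below describes the flow conditioned on $\{D_t\ge xt\}$ with $x\ge x_*$. Its occupation measure converges to a limit that does not depend on~$x$. The excess $x-x_*$ is dissipated by the modes~$\pm k_*$, at amplitudes that tend to infinity, during a vanishing fraction of time.

The transition is a nonlinear effect. For the Stokes system the modes are independent Ornstein--Uhlenbeck processes, and the limit of $t^{-1}\log\E e^{\theta D_t}$ is
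$$
\frac12\sum_k\nu|k|^2\Bigl(1-\sqrt{1-2\theta b_k^2/(\nu|k|^2)}\Bigr);
$$
cf.~\cite{BD97}. The derivative of this function tends to infinity as $\theta\uparrow\theta_*$, so its Legendre transform is analytic and strictly convex on $(0,\infty)$. For the Navier--Stokes system the threshold~$\theta_*$ is the same, but the derivative stays bounded. In particular, the G\"artner--Ellis theorem does not give the lower bound in~\eqref{0.3} beyond~$x_*$.

Let us turn to earlier work. Gourcy~\cite{Gou07} proved the Donsker--Varadhan LDP for the Navier--Stokes system with rough noise. Smooth kicks were treated in~\cite{JNPS15a,JNPS18} by means of Kifer's criterion~\cite{Kif90} and Feynman--Kac semigroups. That method was carried over to white noise in~\cite{Ner19,Zha25} and to degenerate noise in~\cite{NPX23,LL23,WHZ26}. The observables in these papers are bounded or of lower order than a Lyapunov function. The fluctuation theorem in~\cite{JNPS15b} likewise requires a strong nonlinear dissipation. Affine branches of rate functions are known for linear Langevin systems, where they come from boundary terms~\cite{Far02,JPS17}. In our case the branch is present for a deterministic initial condition and an observable with no boundary term. Condensation of a fluctuation in a short time interval occurs for superquadratic observables of the Ornstein--Uhlenbeck process~\cite{NT18,Smi22}, where the speed of the LDP changes. The transitions studied in~\cite{HS26} for Galerkin systems with degenerate noise concern the number of stationary measures. To our knowledge, neither the LDP for the dissipation nor a singularity of a rate function has been established before for the Navier--Stokes system.

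The proof rests on an exact change of measure. It turns the weight $e^{\theta_*D_t}$ into a killing rate for another Navier--Stokes system, in which the mode~$k_*$ is undamped. The killing rate vanishes only on Kolmogorov flows with wave vector~$k_*$. These are steady solutions of the Euler equation, and they are linearly unstable when $|k_*|>1$. The larger their amplitude, the faster the noise drives the solution away from them, so the killed process stays at bounded amplitude. This gives $x_*<\infty$. On the other hand, a feedback control holds a Kolmogorov flow of amplitude~$A$ in place at an extra cost $o(A^2)$, which gives the lower bound beyond~$x_*$. To compare different initial points we use a coupling of Foia\c s--Prodi type, as in~\cite{EMS01,JNPS18}. Its usual estimate depends on the amplitude, which the killing does not control. We remove this dependence with Arnold's energy--enstrophy form; cf.~\cite{Mar86}.

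We do not decide whether $x_*$ is finite when $|k_*|=1$, or when the minimum in~\eqref{0.2} is attained in several directions, as it is for isotropic noise. Kick forces and no-slip boundaries are not considered.

\medskip
Section~\ref{s1} contains the precise statements. Section~\ref{s2} describes the large-time behaviour of the killed process, and Section~\ref{s3} derives the main results from it. A Harnack inequality used in Section~\ref{s2} is proved in Section~\ref{s4}. The appendix contains moment estimates and the instability of Kolmogorov flows.

\subsection*{Notation}
We write $\|\cdot\|$ and $\lag\cdot,\cdot\rag$ for the norm and scalar product of~$H$; the latter is extended bilinearly to complex fields. We set $\hat u_k=\lag u,e_k\rag$ and $\|u\|_s^2=\sum_k|k|^{2s}\hat u_k^2$, and $H^s$ is the corresponding subspace of~$H$. Further,
$$
X_R=\{u\in H^1:\|u\|_1\le R\},\qquad E_*=\mathop{\rm span}\{e_{k_*},e_{-k_*}\},\qquad \alpha=|k_*|^2.
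$$
The orthogonal projections onto~$E_*$ and onto the modes $|k|\le N$ are $\sP_*$ and~$\sP_N$. The letter~$w$ always stands for $u-\sP_*u$. Positive constants $c,C$ may depend on~$\nu$ and~$\{b_k\}$ and may change from line to line.

\section{Main results}
\label{s1}
\subsection{Description of the model}
Let $L=-\Delta$, let $B(u,v)$ be the projection of $(u\cdot\nabla)v$ onto~$H$, and put
$$
B(u)=B(u,u),\qquad\widetilde B(u,v)=B(u,v)+B(v,u).
$$
Equation~\eqref{0.1} takes the form
\begin{equation}\label{1.1}
\dd u+\bigl(\nu Lu+B(u)\bigr)\dd t=\dd W,\qquad W=\sum_kb_k\beta_ke_k.
\end{equation}
We denote by~$Q$ the covariance, $Qe_k=b_k^2e_k$, and set $\BB=\sum_kb_k^2=2\bar x$. The first of the following conditions is assumed throughout.

\medskip
{\bf (N) Non-degeneracy.} {\sl All $b_k$ are positive, and $\BB_1:=\sum_k|k|^2b_k^2<\infty$.}

\medskip
{\bf (K) Unstable peak.} {\sl The minimum in~\eqref{0.2} is not attained outside $\{k_*,-k_*\}$, and $|k_*|>1$.}

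\medskip
We use the following standard facts; see Section~2.4 in~\cite{KS12}. For every $u_0\in H$, Eq.~\eqref{1.1} has a pathwise unique solution in $C(\R_+,H)\cap L^2_{\rm loc}(\R_+,H^1)$. The solutions form a Markov family $(u_t,\IP_u)$, and It\^o's formula applies to~$\|u_t\|^2$. If $u_0\in H^1$, the solution belongs to $C(\R_+,H^1)\cap L^2_{\rm loc}(\R_+,H^2)$, and It\^o's formula applies to~$\|u_t\|_1^2$. The same is true after adding a bounded linear operator, diagonal in the basis~$\{e_k\}$, to~$L$, or a finite-dimensional force to the right-hand side. The energy balance reads
\begin{equation}\label{1.2}
\|u_t\|^2+2D_t=\|u_0\|^2+\BB t+2N_t,\qquad N_t=\int_0^t\lag u_s,\dd W_s\rag,
\end{equation}
and by~\eqref{0.2} the quadratic variation of~$N$ satisfies
\begin{equation}\label{1.3}
\lag N\rag_t=\int_0^t\lag Qu_s,u_s\rag\,\dd s\le\frac{D_t}{2\theta_*}.
\end{equation}

Let $\sA=L-\alpha$ and $\cA(u)=\lag\sA u,u\rag$. On the torus, $B(u)$ is orthogonal to both~$u$ and~$Lu$. Hence $\lag B(u),\sA u\rag=0$, and polarisation gives
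\begin{equation}\label{1.4}
\lag\widetilde B(u,z),\sA z\rag=-\lag B(z),\sA u\rag\qquad\mbox{for $u,z\in H^2$}.
\end{equation}
The elements of~$E_*$ are called Kolmogorov flows. They satisfy
\begin{equation}\label{1.5}
B(U,U')=0,\qquad\sP_*\widetilde B(U,z)=0\qquad\mbox{for $U,U'\in E_*$, $z\in H^1$}.
\end{equation}
Indeed, write $U=f(k_*\cdot x)k_*^\perp$ and $U'=g(k_*\cdot x)k_*^\perp$. The first relation is clear, and it gives $\lag B(U,z),U'\rag=-\lag B(U,U'),z\rag=0$. Moreover, $\lag B(z,U),U'\rag=\alpha\int z\cdot k_*f'g\,\dd x=0$, because $k_*f'g$ is the sum of a constant vector and a gradient.

We consider initial laws~$\mm$ such that
\begin{equation}\label{1.6}
\int_He^{\theta_*\|u\|^2}\mm(\dd u)<\infty.
\end{equation}
Dirac masses satisfy this condition, and so does the stationary measure (see Section~\ref{s5.1}).

\subsection{Large deviations}
\begin{theorem}\label{t1}
Under Condition~{\rm(N)}, there is a convex differentiable function $\Lambda:(-\infty,\theta_*)\to\R$ such that the following holds for every~$\mm$ satisfying~\eqref{1.6}.
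\begin{itemize}
\item[\bf(i)] If $\theta<\theta_*$, then $t^{-1}\log\E_\mm e^{\theta D_t}\to\Lambda(\theta)$. If $\theta>\theta_*$, then $\E_\mm e^{\theta D_t}=\infty$ for all large~$t$.
\item[\bf(ii)] Inequalities~\eqref{0.3} hold under~$\IP_\mm$ with $J(x)=\sup_{\theta<\theta_*}(\theta x-\Lambda(\theta))$. If~$\mm$ is a Dirac mass, they also hold for the injected energy $D_t+\frac12(\|u_t\|^2-\|u_0\|^2)$ in place of~$D_t$.
\item[\bf(iii)] The number $x_*=\lim_{\theta\uparrow\theta_*}\Lambda'(\theta)$ belongs to $(\bar x,+\infty]$. The function~$J$ is finite exactly on $(0,\infty)$ and strictly convex on $(0,x_*)$. Moreover,
\begin{equation}\label{1.7}
J(x)\ge\theta_*\frac{(x-\bar x)^2}{x}\quad\mbox{for $x>0$},\qquad J(x)\le\theta_*(x-\bar x)\quad\mbox{for $x\ge\bar x$}.
\end{equation}
\end{itemize}
\end{theorem}

By~\eqref{1.7}, the upper tail of $J/\nu$ is determined up to an additive constant that does not depend on the viscosity.

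\subsection{Phase transition}
\begin{theorem}\label{t2}
Under Conditions~{\rm(N)} and~{\rm(K)}, the number~$x_*$ is finite, and~\eqref{0.4} holds.
\end{theorem}

\begin{theorem}\label{t3}
Under Conditions~{\rm(N)} and~{\rm(K)}, there is a probability measure~$\sigma_*$ on~$H$ with $\nu\int\|u\|_1^2\,\sigma_*(\dd u)\le x_*$ that has the following properties. Let~$\mm$ satisfy~\eqref{1.6}, let $x\ge x_*$, and condition~$\IP_\mm$ on $\{D_t\ge xt\}$.
\begin{itemize}
\item[\bf(i)] For every bounded Lipschitz function $V:H\to\R$, the average $\frac1t\int_0^tV(u_s)\,\dd s$ converges in probability to $\int V\dd\sigma_*$.
\item[\bf(ii)] For all $R,\delta>0$, with probability tending to one,
$$
\frac\nu t\int_0^t\|\sP_*u_s\|_1^2\,\one_{\{\|\sP_*u_s\|>R\}}\,\dd s\ge x-x_*-\delta.
$$
\end{itemize}
\end{theorem}

The Main Theorem follows from Theorems~\ref{t1} and~\ref{t2}.

\subsection{Scheme of the proofs}
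Lemma~\ref{l2.1} expresses $\E e^{\theta D_t}$, for $\theta\le\theta_*$, through a sub-Markovian Feynman--Kac semigroup. Proposition~\ref{p2.3} shows that this semigroup kills large states quickly. At $\theta=\theta_*$, this is the step that uses the instability. Together with a Harnack inequality, it gives upper and lower bounds for the semigroup that agree up to a constant factor (Theorem~\ref{t2.5}). From these bounds we obtain the differentiability of~$\Lambda$, hence the LDP on $(0,x_*)$. At $\theta=\theta_*$ they also bound~$\Lambda'$. The lower bound beyond~$x_*$ is obtained by adding one burst at the end of the time interval (Proposition~\ref{p3.1}).

\section{Large-time asymptotics for the critical semigroup}
\label{s2}
\subsection{Change of measure}
Let $L_*=L-2\theta_*\nu^{-1}Q$. Its eigenvalues $\gamma_k=|k|^2-2\theta_*b_k^2/\nu$ are non-negative, $\gamma_{k_*}=0$, and $\gamma_k\ge|k|^2/2$ for large~$|k|$. We denote by $\IP_u^*$ the law of the solution of
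\begin{equation}\label{2.1}
\dd u+\bigl(\nu L_*u+B(u)\bigr)\dd t=\dd W,\qquad u_0=u,
\end{equation}
and set $\cD(u)=\theta_*\nu\sum_k\gamma_k\hat u_k^2$. The energy balance for~\eqref{2.1} is
\begin{equation}\label{2.2}
\|u_t\|^2+\frac2{\theta_*}\int_0^t\cD(u_s)\,\dd s=\|u_0\|^2+\BB t+2N_t.
\end{equation}

\begin{lemma}\label{l2.1}
For any non-negative functional~$F$ of the trajectory on $[0,t]$,
\begin{equation}\label{2.3}
\E_u\bigl[e^{\theta_*(D_t+\|u_t\|^2)}F\bigr]=e^{\theta_*(\|u\|^2+\BB t)}\,\E_u^*\bigl[e^{-\int_0^t\cD(u_s)\dd s}F\bigr].
\end{equation}
\end{lemma}

\begin{proof}
The drifts in~\eqref{1.1} and~\eqref{2.1} differ by $2\theta_*Qu$. Apply Girsanov's theorem up to the exit time from a ball in~$H$, and let the radius tend to infinity. Since neither equation explodes, the density of~$\IP_u^*$ with respect to~$\IP_u$ on $[0,t]$ is $\exp(2\theta_*N_t-2\theta_*^2\lag N\rag_t)$. By~\eqref{1.2}, its logarithm equals
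$$
\theta_*\bigl(\|u_t\|^2-\|u\|^2-\BB t+D_t\bigr)+\int_0^t\cD(u_s)\,\dd s.\qedhere
$$
\end{proof}

\begin{definition}\label{d2.2}
Let $\varkappa\ge1$. A potential $\cU(u)=\sum_kp_k\hat u_k^2+V(u)$ is {\it $\varkappa$-admissible\/} if $p_k\le\varkappa|k|^2$, $|V|\le\varkappa$, the function~$V$ is $\varkappa$-Lipschitz on~$H$, and one of the following holds:
\begin{itemize}
\item[\bf(a)] $p_k\ge|k|^2/\varkappa$ for all~$k$;
\item[\bf(b)] Condition~(K) is satisfied, and $p_k\ge\gamma_k/\varkappa$ for all~$k$.
\end{itemize}
\end{definition}

To such a potential we associate the semigroup
$$
\PP_tf(u)=\PP_t^{\,\cU}f(u)=\E_u^*\bigl[e^{-\int_0^t\cU(u_s)\dd s}f(u_t)\bigr].
$$
In this section and in Section~\ref{s4}, constants depend on~$\cU$ only through~$\varkappa$. Adding a constant to~$\cU$ multiplies~$\PP_t$ by an exponential, so in the proofs we may assume that $V\ge0$. In both cases~(a) and~(b) we then have
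\begin{equation}\label{2.4}
\cU(u)\ge c\bigl(\cD(u)+\|w\|_1^2\bigr).
\end{equation}

The function $\pi_t=\|\PP_t\one\|_\infty$ is non-increasing and submultiplicative. Hence the limit
$$
\lambda=\lambda(\cU)=-\lim_{t\to\infty}t^{-1}\log\pi_t
$$
exists. We have $0\le\lambda\le\lambda_0$, where~$\lambda_0$ depends only on~$\varkappa$. Indeed, $\E_0D_t\le\bar xt$ by~\eqref{1.2}, so~\eqref{2.3} and Jensen's inequality give
$$
\PP_t\one(0)\ge e^{-\theta_*\BB t}\,\E_0e^{-CD_t-Ct}\ge e^{-\lambda_0t}.
$$

\subsection{Killing at large amplitude}
\begin{proposition}\label{p2.3}
For any $\varkappa$-admissible potential and any $u\in H$,
\begin{gather}
\PP_1\one(u)\le C\exp\bigl(-\|u\|^{1/4}\bigr),\label{2.5}\\
\E_u^*\bigl[e^{-\int_0^1\cU(u_s)\dd s}\bigl(D_1+\|u_1\|_1\bigr)\bigr]\le C.\label{2.6}
\end{gather}
\end{proposition}

\begin{proof}
Inequality~\eqref{2.6} follows from~\eqref{2.5}, the moment bound~\eqref{5.1}, and the Cauchy--Schwarz inequality. To prove~\eqref{2.5}, let $A=\|u\|$ be large and let $K=A^{1/4}$. It suffices to show that the event
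$$
\Gamma=\Bigl\{\int_0^1\cU(u_s)\,\dd s\le K\Bigr\}
$$
has probability at most $Ce^{-cK^2}$. We shall discard three events of at most this probability and show that nothing remains of~$\Gamma$.

\smallskip
{\it Step 1: The energy is almost constant}. Stop~$N$ when $\|u_t\|$ reaches~$2A$. The quadratic variation of the stopped martingale on $[0,1]$ is at most $4\BB A^2$. We discard the event on which its modulus exceeds $A^2/8$. By~\eqref{2.2} and~\eqref{2.4}, on the rest of~$\Gamma$ we have
\begin{equation}\label{2.7}
A^2/2\le\|u_t\|^2\le2A^2\qquad\mbox{for $0\le t\le1$}.
\end{equation}
In case~(a) this is incompatible with the definition of~$\Gamma$. It remains to treat case~(b).

\smallskip
{\it Step 2: The solution stays near a fixed Kolmogorov flow}. By~\eqref{1.5}, the process $U_t=\sP_*u_t$ satisfies
$$
\dd U=-\bigl(\nu L_*U+\sP_*B(w)\bigr)\dd t+\sP_*\dd W.
$$
Here $\|L_*U\|^2\le C\cD(u)$ and $\|\sP_*B(w)\|\le C\|w\|^2$. We discard the event $\{\sup_{t\le1}\|\sP_*W_t\|>K\}$. On the rest of~$\Gamma$,
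\begin{equation}\label{2.8}
\sup_{t\le1}\|U_t-U_0\|\le CK,\qquad\int_0^1\|w_t\|^2\dd t\le CK.
\end{equation}
In particular, $\|w_t\|^2\le CK$ at some time. Together with~\eqref{2.7} and~\eqref{2.8}, this gives $a:=\|U_0\|\ge A/3$. The number~$a$ is deterministic, so we may assume this inequality.

\smallskip
{\it Step 3: The unstable mode}. Let~$\mu$ and~$\phi$ be the eigenvalue and the field given by Proposition~\ref{p5.1} for the flow $U_0/a$. Since $\phi\perp E_*$, the complex process $y_t=\lag u_t,\phi\rag=\lag w_t,\phi\rag$ satisfies
$$
\dd y=(\mu ay+r)\,\dd t+\lag\dd W,\phi\rag,\qquad
r=-\nu\lag w,L_*\phi\rag-\lag\widetilde B(U-U_0,w)+B(w),\phi\rag.
$$
By~\eqref{2.8}, $\int_0^1|r|\,\dd t\le CK^{3/2}=CA^{3/8}$. The total variance $\sum_kb_k^2|\lag e_k,\phi\rag|^2$ of the noise is bounded below uniformly in~$U_0$, because the fields~$\phi$ are translates of one another.

Apply It\^o's formula to $F(y)=(|y|^2+A^{-1})^{1/2}$. The gradient of~$F$ has norm at most~$1$, and its Hessian is bounded below by $A^{-1}F^{-3}$. Thus the drift of~$F(y_t)$ is at least
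$$
a\Re\mu\,\frac{|y|^2}{F}+\frac{c}{AF^3}-|r|\ge c\sqrt A-|r|.
$$
For the last inequality, use the first term if $|y|^2\ge A^{-1}$ and the second term otherwise. The martingale part has bounded quadratic variation on $[0,1]$, and we discard the event on which its modulus exceeds~$K$. On the rest of~$\Gamma$,
$$
\int_0^1F(y_t)\,\dd t\ge c\sqrt A-CA^{3/8}.
$$
By~\eqref{2.8}, the left-hand side is at most $C\sqrt K$. This is impossible for large~$A$.
\end{proof}

\subsection{Two-sided bounds}
Let $V\ge0$. For $\delta\in(0,1]$ we set $\kappa=\lambda-\delta$ and
$$
g=\sum_{n=0}^\infty e^{\kappa n}\PP_n\one,\qquad G=\|g\|_\infty<\infty.
$$
Then
\begin{equation}\label{2.9}
g=1+e^\kappa\PP_1g,\qquad G\ge1/\delta.
\end{equation}
To see the second relation, note that $e^\kappa\PP_1g=g-1\le(1-G^{-1})g$. Hence $\pi_n\le Ge^{-\kappa n}(1-G^{-1})^n$, and therefore $1-G^{-1}\ge e^{-\delta}$.

The next result is proved in Section~\ref{s4}.

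\begin{proposition}[Harnack inequality]\label{p2.4}
There is $\delta_0>0$, and for every $R>0$ there is $c_R>0$, such that $g\ge c_RG$ on~$X_R$ for all $\delta\le\delta_0$.
\end{proposition}

\begin{theorem}\label{t2.5}
For any $\varkappa$-admissible potential and any $R>0$,
\begin{align}
\|\PP_t\one\|_\infty&\le Ce^{-\lambda t}&&\mbox{for $t\ge0$},\label{2.10}\\
\PP_t\one(u)&\ge c_Re^{-\lambda t}&&\mbox{for $t\ge0$, $u\in X_R$},\label{2.11}\\
\|\PP_t\one_{H\setminus X_R}\|_\infty&\le CR^{-1}e^{-\lambda t}&&\mbox{for $t\ge1$}.\label{2.12}
\end{align}
\end{theorem}

\begin{proof}
By monotonicity, it suffices to prove the first two bounds for integer times. We have $\PP_ng\le e^{-\kappa n}G$, so Proposition~\ref{p2.4} gives $\PP_n\one_{X_R}\le c_R^{-1}e^{-\kappa n}$. Letting $\delta\to0$ and using~\eqref{2.6} on the last time step, we obtain
$$
\pi_n\le c_R^{-1}e^{-\lambda n}+CR^{-1}\pi_{n-1}.
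$$
Choose~$R$ so that $Ce^{\lambda_0}/R\le\frac12$. Then~\eqref{2.10} follows by induction, and~\eqref{2.12} follows from~\eqref{2.10} and~\eqref{2.6}.

For $u\in X_R$, iteration of~\eqref{2.9} gives
$$
c_RG\le g(u)\le ne^{\lambda_0n}+e^{\kappa n}G\,\PP_n\one(u).
$$
Divide by~$G$ and let $\delta\to0$. Since $G\to\infty$, we obtain~\eqref{2.11}.
\end{proof}

\subsection{Differentiability}
By Theorem~\ref{t2.5}, $\lambda(\cU)$ is the decay rate of $\PP_t^{\,\cU}\one(0)$. It is therefore non-decreasing in~$\cU$ and, by H\"older's inequality, concave. We denote by~$\Q_t^{\,\cU}$ the probability measure on trajectories over $[0,t]$ whose density with respect to~$\IP_0^*$ is proportional to $\exp(-\int_0^t\cU(u_s)\dd s)$.

\begin{proposition}\label{p2.6}
Suppose that $\cU+\e Y$ is $\varkappa$-admissible for all small~$|\e|$. Then $\lambda(\e):=\lambda(\cU+\e Y)$ is differentiable at $\e=0$.
\end{proposition}

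\begin{proof}
The argument is the familiar one against phase coexistence in dimension one. Suppose that $y_-:=\lambda'(+0)<y_+:=\lambda'(-0)$. Divide $[0,t]$ into~$m$ equal intervals, and let~$\xi_i$ be the average of $Y(u_s)$ over the $i$th of them. Expectations below are taken with respect to~$\Q_t^{\,\cU}$.

Fix $K>0$ and put $\e=Km/t$. Replace~$\cU$ by $\cU\pm\e Y$ on the $i$th interval. By the Markov property, \eqref{2.10}, and~\eqref{2.11},
$$
\limsup_{t\to\infty}\E\,e^{-K(\xi_i-y_-)}\le C,\qquad\limsup_{t\to\infty}\E\,e^{-K(y_+-\xi_i)}\le C,
$$
with~$C$ independent of~$K$. Hence, along a subsequence, the laws of $(\xi_1,\dots,\xi_m)$ converge, together with all exponential moments, to a law~$\varpi$ on $[y_-,y_+]^m$.

Now let $1\le j<m$. Use the potential $\cU+\e Y$ on the first~$j$ intervals and $\cU-\e Y$ on the others. By~\eqref{2.11} and~\eqref{2.12}, there is a fixed~$R$ such that $\PP_s\one_{X_R}(0)\ge ce^{-\lambda s}$ for $s\ge1$ and every $\varkappa$-admissible potential. Combining this with~\eqref{2.11} on~$X_R$, and using~\eqref{2.10} for the normalisation, we get
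$$
\int\exp\Bigl(-K\sum_{i\le j}(\xi_i-y_-)-K\sum_{i>j}(y_+-\xi_i)\Bigr)\dd\varpi\ge c,
$$
where~$c$ does not depend on $K$, $j$, or~$m$. Let $K\to\infty$. We see that~$\varpi$ gives mass at least~$c$ to each of $m-1$ distinct vertices of the cube. This is impossible for large~$m$.
\end{proof}

\section{Proofs of the main results}
\label{s3}
\subsection{Cost of a burst}
\begin{proposition}\label{p3.1}
For every $\e\in(0,1)$ there is $T>0$ with the following property. For every $R>0$, all sufficiently large~$X$, and all $u\in X_R$,
$$
\IP_u\bigl\{|D_T-X|\le\e X,\ \|u_T\|^2\le\e X\bigr\}\ge e^{-(\theta_*+\e)X}.
$$
\end{proposition}

\begin{proof}
{\it Step 1: The control}. Let $e=e_{k_*}$, $\chi(t)=\min(t,1)$, and $\sP=\sP_{2|k_*|}$. Given $T\ge1$, define~$A$ by $\nu\alpha A^2\int_0^T\chi^2\dd t=X$. Add to the right-hand side of~\eqref{1.1} the force
$$
\zeta=A(\dot\chi+\nu\alpha\chi)e-K_0A\,\sP v,\qquad v=u-A\chi e,
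$$
where~$K_0$ is a large constant. Then
$$
\dd v+\bigl(\nu Lv+A\chi\widetilde B(e,v)+B(v)+K_0A\,\sP v\bigr)\dd t=\dd W.
$$

\smallskip
{\it Step 2: Stability}. Let $\sP'=\sP_{|k_*|}$ and $\cA_+(v)=\cA(v)+\alpha\|\sP'v\|^2$. This diagonal form is equivalent to $\|v\|_1^2$, and its coefficients lie between~$1$ and~$|k|^2$. By~\eqref{1.4} and $\sA e=0$, the terms $\widetilde B(e,v)$ and $B(v)$ do not contribute to the drift of~$\cA(v)$. Since $\sP'\widetilde B(e,v)$ depends only on~$\sP v$, their contribution to the drift of $\alpha\|\sP'v\|^2$ is at most
$$
CA\|\sP v\|^2+C\|v\|^2\|\sP v\|\le CA\|\sP v\|^2+CA^{-1}\|v\|^4.
$$
For large~$K_0$, the drift of $\cA_+(v)$ is therefore at most
$$
-A\|\sP v\|^2+CA^{-1}\|v\|^4+\BB_1.
$$
Let~$\tau$ be the minimum of~$T$ and the first time at which $\cA_+(v)\ge\sqrt A$. We switch off~$\zeta$ at time~$\tau$ and denote the resulting law by~$\widetilde\IP$. Since $\|v\|^4\le A$ on $[0,\tau]$,
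\begin{equation}\label{3.1}
\widetilde\E\,\cA_+(v_\tau)+A\,\widetilde\E\int_0^\tau\|\sP v\|^2\dd t\le R^2+CT.
\end{equation}
Thus $\widetilde\IP\{\tau=T\}\to1$ as $A\to\infty$. On this event $D_T=X(1+o(1))$ and $\|u_T\|^2\le2A^2$. If~$T$ is large, then $2A^2\le\e X$. So the event~$\Gamma$ in the statement satisfies $\widetilde\IP(\Gamma)\to1$, uniformly in $u\in X_R$.

\smallskip
{\it Step 3: Entropy}. By Girsanov's theorem and~\eqref{3.1}, the relative entropy of~$\widetilde\IP$ with respect to~$\IP_u$ is at most
$$
\frac12\widetilde\E\int_0^\tau\|Q^{-1/2}\zeta\|^2\dd t\le\frac{A^2}{2b_{k_*}^2}\int_0^T(\dot\chi+\nu\alpha\chi)^2\dd t+O(A^{3/2}).
$$
The first term on the right is at most $\theta_*X(1+C/T)$. We fix~$T$ large and conclude by the inequality $\widetilde\IP(\Gamma)\log(1/\IP_u(\Gamma))\le\mathop{\rm Ent}(\widetilde\IP\,|\,\IP_u)+\log2$.
\end{proof}

\subsection{Proof of Theorem~\ref{t1}}
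{\it Step 1: The pressure}. For $\theta<\theta_*$, set
$$
\cU_\theta=\cD+(\theta_*-\theta)\nu\|\cdot\|_1^2,\qquad\Lambda(\theta)=\theta_*\BB-\lambda(\cU_\theta).
$$
These potentials are admissible of type~(a), locally uniformly in~$\theta$. Hence~$\Lambda$ is convex, non-decreasing, and differentiable by Proposition~\ref{p2.6}. From~\eqref{2.3}, \eqref{2.10}, and~\eqref{1.6} we get
\begin{equation}\label{3.2}
\E_\mm\exp\bigl(\theta D_t+\theta_*\|u_t\|^2\bigr)\le Ce^{t\Lambda(\theta)}.
\end{equation}
Since $u_1\in H^1$ almost surely, \eqref{2.11} gives $\int\PP_t\one\,\dd\mm\ge ce^{-\lambda t}$. By~\eqref{2.12} and~\eqref{2.3}, there are $R$ and~$c$, depending on~$\theta$ and~$\mm$, such that
\begin{equation}\label{3.3}
\E_\mm\bigl[e^{\theta D_t};u_t\in X_R\bigr]\ge ce^{t\Lambda(\theta)}\qquad\mbox{for $t\ge1$}.
\end{equation}
This proves the first part of~(i). If $\theta>\theta_*$, choose~$\e$ with $\theta(1-\e)>\theta_*+\e$ and let $X\to\infty$ in Proposition~\ref{p3.1}. We obtain $\E_ue^{\theta D_T}=\infty$ for all $u\in H^1$, which gives the second part.

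\smallskip
{\it Step 2: Explicit bounds}. Since $\E_0D_t=\bar xt+O(1)$, Jensen's inequality gives $\Lambda(\theta)\ge\theta\bar x$. Hence $\Lambda'(0)=\bar x$, and the second inequality in~\eqref{1.7} holds.

Let $a<\theta_*$ and $\theta=2a-a^2/\theta_*$. The process $\exp(2aN_t-2a^2\lag N\rag_t)$ is a supermartingale. By~\eqref{1.2} and~\eqref{1.3},
$$
\E_0\exp\bigl(\theta D_t+a\|u_t\|^2\bigr)\le e^{a\BB t}.
$$
In view of~\eqref{3.3}, $\Lambda(\theta)\le a\BB$. Optimising in~$a$, we obtain the first inequality in~\eqref{1.7} and $J(x)=\infty$ for $x\le0$. In particular, $J$ has compact level sets.

\smallskip
{\it Step 3: The range of~$\Lambda'$}. Add the force $-\nu N^2\sP_Nu$ to~\eqref{1.1} and start from zero. The enstrophy balance gives $\widetilde\E D_t\le\BB_1t/(2N^2)$. The relative entropy of this law with respect to~$\IP_0$ is therefore at most~$C_Nt$. By Jensen's inequality, $\Lambda(\theta)\ge\theta\BB_1/(2N^2)-C_N$ for $\theta<0$. Hence $\Lambda'(-\infty)=0$, and the continuous function~$\Lambda'$ takes every value in $(0,x_*)$.

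It follows that~$J$ is finite on $(0,x_*)$. It is strictly convex there because~$\Lambda$ is differentiable. If $x_*<\infty$, then
\begin{equation}\label{3.4}
J(x)=\theta_*x-\Lambda(\theta_*-0)\qquad\mbox{for $x\ge x_*$},
\end{equation}
and $J(\Lambda'(\theta))\to J(x_*)$ as $\theta\uparrow\theta_*$.

Suppose that $x_*=\bar x$. Then $\Lambda(\theta)=\theta\bar x$ for $\theta=\theta_*/2$, and~\eqref{3.2} and~\eqref{1.2} give $\sup_t\E_0e^{\theta N_t}<\infty$. The continuous martingale~$N$ is thus bounded in~$L^1$, so $\lag N\rag_\infty<\infty$. Hence $y_t=\lag u_t,e_{k_*}\rag$ belongs to $L^2(\R_+)$ almost surely. On the other hand, $y$ has a constant positive diffusion coefficient, and $y$ and its drift have bounded first moments. It\^o's formula for $(y^2+\e^2)^{1/2}$ shows that the mean time spent by~$y$ in $[-\e,\e]$ up to time $t\ge1$ is at most $C\e t$. For small~$\e$ this is a contradiction. Thus $x_*>\bar x$, and~(iii) is proved.

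\smallskip
{\it Step 4: The LDP}. The upper bound in~\eqref{0.3} follows from~\eqref{3.2} and Chebyshev's inequality. For the lower bound, first let $x=\Lambda'(\theta)$ with $\theta<\theta_*$. By~\eqref{3.2} at $\theta\pm h$ with small~$h$, the contribution of $\{|D_t/t-x|\ge\e\}$ to the left-hand side of~\eqref{3.3} is exponentially smaller than $e^{t\Lambda(\theta)}$. Hence, for every $\e>0$,
\begin{equation}\label{3.5}
\liminf_{t\to\infty}\frac1t\log\IP_\mm\bigl\{|D_t/t-x|<\e,\ u_t\in X_R\bigr\}\ge-J(x).
\end{equation}
It remains to treat the points $x\ge x_*$ that are not values of~$\Lambda'$. Take $x'=\Lambda'(\theta)<x$ with~$\theta$ close to~$\theta_*$. Apply~\eqref{3.5} with~$x'$ on $[0,t-T]$, and Proposition~\ref{p3.1} with $X=(x-x')t$ on $[t-T,t]$. By the Markov property, the event
$$
\bigl\{|D_t/t-x|\le\e(2+x),\ \|u_t\|^2\le\e xt\bigr\}
$$
has probability at least $\exp\{-t(J(x')+(\theta_*+\e)(x-x')+o(1))\}$. As $\e\to0$ and $\theta\uparrow\theta_*$, the rate tends to $J(x_*)+\theta_*(x-x_*)=J(x)$. This proves~\eqref{0.3}.

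Finally, let~$\mm$ be a Dirac mass. Inequality~\eqref{3.2} also bounds the exponential moments of the injected energy. On the events used for the lower bound, $\|u_t\|^2/t$ is arbitrarily small. So the injected energy satisfies the same LDP. \qed

\subsection{Proof of Theorem~\ref{t2}}
Under Condition~(K), the potential $\cU_{\theta_*}=\cD$ is admissible of type~(b). Set $\lambda_*=\lambda(\cD)$ and $\Lambda(\theta_*)=\theta_*\BB-\lambda_*$. Split~$D_n$ into its increments over unit intervals. By the Markov property, \eqref{2.6}, and~\eqref{2.10},
$$
\E_0^*\bigl[e^{-\int_0^n\cD(u_s)\dd s}D_n\bigr]\le C\sum_{j=1}^n\pi_{j-1}\pi_{n-j}\le Cne^{-\lambda_*n}.
$$
In view of~\eqref{2.11}, this gives
\begin{equation}\label{3.6}
\int D_n\,\dd\Q_n^\cD\le Cn.
\end{equation}
By Jensen's inequality, for $\e>0$,
$$
\PP_n^{\,\cU_{\theta_*-\e}}\one(0)=\PP_n^\cD\one(0)\int e^{-\e D_n}\dd\Q_n^\cD\ge e^{-C\e n}\,\PP_n^\cD\one(0).
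$$
Hence $\Lambda(\theta_*)-C\e\le\Lambda(\theta_*-\e)\le\Lambda(\theta_*)$. Thus~$\Lambda$ is continuous at~$\theta_*$ and $x_*\le C$. Relation~\eqref{0.4} follows from~\eqref{3.4}. \qed

\subsection{Proof of Theorem~\ref{t3}}
{\it Step 1: Concentration}. Let~$Y$ be a function such that $\cD+\e Y$ is admissible, with a fixed~$\varkappa$, for small~$|\e|$. Denote by~$\ell(Y)$ the derivative of $\lambda(\cD+\e Y)$ at $\e=0$; it exists by Proposition~\ref{p2.6}. If $0\le Y\le\nu\|\cdot\|_1^2$, then, for $\e>0$,
$$
\lambda(\cD+\e Y)-\lambda_*\le\Lambda(\theta_*)-\Lambda(\theta_*-\e)\le\e x_*,
$$
so that
\begin{equation}\label{3.7}
\ell(Y)\le x_*.
\end{equation}

By the LDP and~\eqref{3.4}, $\IP_\mm\{D_t\ge xt\}\ge\exp\{-t(\theta_*x-\theta_*\BB+\lambda_*+o(1))\}$. Together with~\eqref{2.3}, this shows that any event~$E$ depending on the trajectory over $[0,t]$ satisfies
$$
\IP_\mm(E\,|\,D_t\ge xt)\le e^{(\lambda_*+o(1))t}\sup_{u\in H}\E_u^*\bigl[e^{-\int_0^t\cD(u_s)\dd s};E\bigr].
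$$
Take $E=\{|\frac1t\int_0^tY(u_s)\dd s-\ell(Y)|\ge\delta\}$. By Chebyshev's inequality and~\eqref{2.10} for $\cD\pm\e Y$, the supremum is at most $C\exp\{-t(\lambda_*+\e\delta/2)\}$ if~$\e$ is small. Thus
\begin{equation}\label{3.8}
\frac1t\int_0^tY(u_s)\,\dd s\to\ell(Y)\qquad\mbox{in conditional probability}.
\end{equation}

\smallskip
{\it Step 2: The measure~$\sigma_*$}. Let~$\sigma_n$ be the mean under~$\Q_n^\cD$ of the occupation measure $\frac1n\int_0^n\delta_{u_s}\dd s$. By~\eqref{3.6} and the compactness of the embedding $H^1\subset H$, the sequence~$\{\sigma_n\}$ is tight. For a bounded Lipschitz function~$V$, the integral $\int V\dd\sigma_n$ is the derivative at zero of the concave function $\e\mapsto-\frac1n\log\PP_n^{\cD+\e V}\one(0)$. These functions converge to $\lambda(\cD+\e V)$, so $\int V\dd\sigma_n\to\ell(V)$. Hence~$\sigma_n$ converges weakly to a measure~$\sigma_*$ with $\int V\dd\sigma_*=\ell(V)$, and~(i) follows from~\eqref{3.8}. Applying~\eqref{3.7} to $\min(\nu\|\sP_Nu\|_1^2,N)$ and letting $N\to\infty$, we get $\nu\int\|u\|_1^2\,\dd\sigma_*\le x_*$.

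\smallskip
{\it Step 3: The bursts}. Let $Y(u)=\nu\|w\|_1^2+\nu\alpha\min(\|\sP_*u\|^2,R^2)$. This function satisfies the hypotheses of Step~1, and
$$
0\le\nu\|u\|_1^2-Y(u)\le\nu\|\sP_*u\|_1^2\,\one_{\{\|\sP_*u\|>R\}}.
$$
Since $D_t\ge xt$ on the conditioning event, assertion~(ii) follows from~\eqref{3.7} and~\eqref{3.8}. \qed

\section{Harnack inequality}
\label{s4}
We now prove Proposition~\ref{p2.4}. Probabilities and expectations refer to Eq.~\eqref{2.1}, and no constant depends on~$\delta$.

\smallskip
{\it Step 1: A point where~$g$ is large}. By~\eqref{2.9} and~\eqref{2.6}, for any $R_0>0$,
$$
G\le1+e^{\lambda_0}\Bigl(\sup_{X_{R_0}}g+CG/R_0\Bigr).
$$
Since $G\ge1/\delta$, there are constants $R_0,c_0>0$ such that, for every small~$\delta$, some point $u\in X_{R_0}$ satisfies
\begin{equation}\label{4.1}
g(u)\ge4c_0G.
\end{equation}
Let~$u_t$ be the solution issued from~$u$. We shall compare it with the solution issued from an arbitrary point $u'\in X_R$.

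\smallskip
{\it Step 2: Good trajectories}. Let $M_t=2\int_0^t\lag\sA u_s,\dd W_s\rag$. For $n\ge1$, define
\begin{align*}
E_n^1&=\Bigl\{\int_0^n\cU(u_s)\,\dd s>\rho+\lambda_0n\Bigr\},\qquad
E_n^2=\Bigl\{\sup_{t\le n}\|u_t\|^2>\rho\,e^{(\lambda_0+1)n}\Bigr\},\\
E_n^3&=\Bigl\{\sup_{t\le n}\Bigl(M_t-\frac\nu2\int_0^t\|\sA u_s\|^2\dd s\Bigr)>\frac{4\BB}{\nu}\bigl(\rho+(\lambda_0+1)n\bigr)\Bigr\}.
\end{align*}
By~\eqref{2.2} and the maximal inequality for supermartingales,
$$
\IP(E_n^2)\le\rho^{-1}(R_0^2+\BB n)e^{-(\lambda_0+1)n}.
$$
Since $\lag M\rag_t\le4\BB\int_0^t\|\sA u_s\|^2\dd s$, the exponential martingale inequality gives $\IP(E_n^3)\le e^{-\rho-(\lambda_0+1)n}$. We fix~$\rho$ so large that
\begin{equation}\label{4.2}
e^{-\rho}+\sum_{n\ge1}e^{\lambda_0n}\bigl(\IP(E_n^2)+\IP(E_n^3)\bigr)\le c_0.
\end{equation}
Let~$\Omega_n$ be the event that none of the~$E_j^i$ with $j\le n$ occurs. We claim that, for $n\ge2$, on~$\Omega_n$,
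\begin{equation}\label{4.3}
\int_0^t\|\sA u_s\|^2\dd s\le C_1(1+t),\qquad\|u_t\|^2\le C_1e^{(\lambda_0+1)t}\qquad\mbox{for $t\le n-1$}.
\end{equation}

Only the first inequality needs a proof. We have $\gamma_k\ge|k|^2/2$ for large~$|k|$, and $\sA=0$ on~$E_*$. Hence
$$
\lag L_*u,\sA u\rag\ge\tfrac12\|\sA u\|^2-C\|w\|^2,\qquad\cA(u)\ge-\alpha\|w\|^2.
$$
It\^o's formula for~$\cA$ and~\eqref{2.4} now give
$$
\nu\int_0^{t'}\|\sA u_s\|^2\dd s\le R_0^2+\alpha\|w_{t'}\|^2+C\int_0^{t'}\cU(u_s)\,\dd s+\BB_1t'+M_{t'}.
$$
Let $j=\lceil t\rceil\le n-1$. On~$\Omega_n$ we can choose $t'\in[j,j+1]$ such that
$$
\|w_{t'}\|^2\le C\int_j^{j+1}\cU(u_s)\,\dd s\le C(1+j).
$$
Since $E_{j+1}^1$ and $E_{j+1}^3$ do not occur, \eqref{4.3} follows.

\smallskip
{\it Step 3: Shadowing}. Let~$N$ be so large that $\gamma_k\ge|k|^2/2$ and $|k|^2\ge2\alpha$ for $|k|>N$. Put $l_t=(1-t)_+\sP_N(u'-u)$, and let $z_t\in(I-\sP_N)H$ solve
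$$
\dot z+\nu L_*z+(I-\sP_N)\bigl(B(u+l+z)-B(u)\bigr)=0,\qquad z_0=(I-\sP_N)(u'-u).
$$
As for the Navier--Stokes system, this problem has a unique adapted solution in $C(\R_+,H^1)\cap L_{\rm loc}^2(\R_+,H^2)$. The process $u_t'=u_t+l_t+z_t$ starts from~$u'$ and solves~\eqref{2.1} with the additional force
$$
\xi=\dot l+\nu L_*l+\sP_N\bigl(B(u')-B(u)\bigr).
$$

Take the scalar product of the equation for~$z$ with~$\sA z$, and use~\eqref{1.4} with $u+l$ in place of~$u$:
$$
\frac12\frac{\dd}{\dd t}\cA(z)+\nu\lag L_*z,\sA z\rag=\lag B(z),\sA(u+l)\rag-\lag B(u+l)-B(u),\sA z\rag.
$$
For $t>1$, the solution~$u$ enters the right-hand side only through~$\sA u$, which does not depend on~$\sP_*u$. We have
\begin{gather*}
\lag L_*z,\sA z\rag\ge\tfrac14\|z\|_2^2,\qquad\tfrac12\|z\|_1^2\le\cA(z)\le N^{-2}\|z\|_2^2,\qquad\|B(z)\|\le C\|z\|_1\|z\|_2,\\
\|B(u+l)-B(u)\|\le C_{N,R}\,\one_{\{t\le1\}}(1+\|u\|_1),\qquad\|u\|_1\le C(\|u\|+\|\sA u\|).
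\end{gather*}
By Young's inequality,
$$
\frac{\dd}{\dd t}\cA(z)+\Bigl(\frac{\nu N^2}4-C_2\|\sA u\|^2\Bigr)\cA(z)\le C_{N,R}\,\one_{\{t\le1\}}\bigl(1+\cA(z)+\|u\|^2+\|\sA u\|^2\bigr),
$$
where~$C_2$ does not depend on~$N$. We fix~$N$ so that $\nu N^2/4\ge C_1C_2+\lambda_0+5$. From now on, constants may depend on~$R$. By Gronwall's inequality and~\eqref{4.3}, on~$\Omega_n$ we have
$$
\|u_t'-u_t\|_1^2\le Ce^{-(\lambda_0+5)t}\qquad\mbox{for $t\le n-1$}.
$$

The operator $Q^{-1/2}$ is bounded on~$\sP_NH$, and $\|\sP_NB(v,v')\|\le C\|v\|\,\|v'\|$. Hence $\|Q^{-1/2}\xi_t\|^2\le Ce^{-4t}$ for $t\le n-1$. Furthermore,
$$
|\cU(u')-\cU(u)|\le C\bigl(1+\|u\|_1+\|u'-u\|_1\bigr)\|u'-u\|_1.
$$
Using~\eqref{4.3} again, we find a constant~$\Xi$ such that, on~$\Omega_n$,
\begin{equation}\label{4.4}
\int_0^{n-1}e^{2t}\|Q^{-1/2}\xi_t\|^2\dd t<\Xi,\qquad\int_0^{n-1}|\cU(u_t')-\cU(u_t)|\,\dd t\le\Xi.
\end{equation}

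\smallskip
{\it Step 4: Change of measure}. Let~$\tilde\xi$ be the process~$\xi$ switched off when the integral $\int_0^te^{2s}\|Q^{-1/2}\xi_s\|^2\dd s$ reaches~$\Xi$. Set $Z_t=\int_0^t\lag Q^{-1}\tilde\xi_s,\dd W_s\rag$. The quadratic variation of~$Z$ is at most~$\Xi$ on~$\R_+$ and at most $\Xi e^{-2(n-1)}$ on $[n-1,n]$. Since $e^2>4$, we can choose~$\rho'$ so large that the events $E_n^4=\{|Z_n-Z_{n-1}|>\rho'2^{-n}\}$ satisfy
\begin{equation}\label{4.5}
\sum_{n\ge1}e^{\lambda_0n}\,\IP(E_n^4)\le c_0.
\end{equation}
Let~$n_*$ be the first~$n$ for which one of $E_n^1,\dots,E_n^4$ occurs.

Under the measure with density $\exp(-Z_n-\frac12\lag Z\rag_n)$, the process $W+\int_0^\cdot\tilde\xi\,\dd s$ has the law of~$W$ on $[0,n]$. On $\{n<n_*\}$, this density is at least $e^{-\rho'-\Xi/2}$. On the same event, by~\eqref{4.4} and pathwise uniqueness, the solution issued from~$u'$ and driven by the shifted noise coincides with~$u'_t$ up to time $n-1$. Using the second inequality in~\eqref{4.4} and $\cU\ge0$, we obtain
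\begin{equation}\label{4.6}
\PP_{n-1}\one(u')\ge c\,\E\bigl[e^{-\int_0^n\cU(u_s)\dd s};n<n_*\bigr]\qquad\mbox{for $n\ge2$}.
\end{equation}

\smallskip
{\it Step 5: Completion of the proof}. By the strong Markov property,
$$
\sum_{n\ge0}e^{\kappa n}\,\E\bigl[e^{-\int_0^n\cU(u_s)\dd s};n\ge n_*\bigr]\le G\,\E\bigl[e^{\lambda_0n_*-\int_0^{n_*}\cU(u_s)\dd s};n_*<\infty\bigr].
$$
If $E_{n_*}^1$ occurs, the exponential on the right is at most~$e^{-\rho}$. The other cases are covered by~\eqref{4.2} and~\eqref{4.5}. So the right-hand side is at most~$2c_0G$. Subtracting this from~\eqref{4.1}, we get, for small~$\delta$,
$$
\sum_{n\ge2}e^{\kappa n}\,\E\bigl[e^{-\int_0^n\cU(u_s)\dd s};n<n_*\bigr]\ge2c_0G-1-e^{\lambda_0}\ge c_0G.
$$
Multiplying~\eqref{4.6} by $e^{\kappa(n-1)}$ and summing over $n\ge2$, we obtain $g(u')\ge c_RG$. \qed

\section{Appendix}
\label{s5}
\subsection{Moment estimates}
\label{s5.1}
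For Eq.~\eqref{2.1} we have
\begin{equation}\label{5.1}
\E_u^*\bigl(D_1^2+\|u_1\|_1^2\bigr)\le C(1+\|u\|^4).
\end{equation}
Indeed, by~\eqref{2.2} and the Burkholder inequality, the second moments of $\sup_{t\le1}\|u_t\|^2$ and $\int_0^1\cD(u_t)\dd t$ are at most $C(1+\|u\|^4)$. Since $\|u\|_1^2\le C(\cD(u)+\|u\|^2)$, the same bound holds for~$D_1$. Next, $\lag L_*u,Lu\rag\ge0$, so the enstrophy balance gives $\E_u^*\|u_1\|_1^2\le\E_u^*\|u_s\|_1^2+\BB_1$ for $s\le1$. Integrating in~$s$, we obtain~\eqref{5.1}.

For Eq.~\eqref{1.1}, let $h(u)=e^{\theta_*\|u\|^2}$. By~\eqref{1.2} and~\eqref{1.3}, the drift of~$h(u_t)$ is at most $\theta_*(\BB-\nu\|u\|^2)h\le C-h$. Hence $\E_uh(u_t)\le e^{-t}h(u)+C$. By Fatou's lemma, any stationary measure satisfies~\eqref{1.6}.

\subsection{Instability of Kolmogorov flows}
The following result goes back to Meshalkin and Sinai~\cite{MS61}; see~\cite{DLMVW20,DM21} for general wave vectors. We include a proof, in the adjoint form that we need, based on the same three-term recurrence.

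\begin{proposition}\label{p5.1}
Let $|k_*|>1$. There is $\mu\in\mathbb C$ with $\Re\mu>0$, and for every unit vector $U\in E_*$ there is a non-zero smooth complex divergence-free field~$\phi$ with zero mean, such that
\begin{equation}\label{5.2}
-\lag\widetilde B(U,z),\phi\rag=\mu\lag z,\phi\rag\qquad\mbox{for all $z\in H^1$}.
\end{equation}
These fields are translates of one another and are orthogonal to~$E_*$.
\end{proposition}

\begin{proof}
{\it Step 1: Reduction}. Orthogonality follows from~\eqref{5.2} and~\eqref{1.5}. The unit vectors of~$E_*$ are translates of one another, so it suffices to treat $U=\nabla^\perp\Psi$ with $\Psi=\cos(p\cdot x)$, $p=k_*$, and $\nabla^\perp=(-\partial_2,\partial_1)$. The normalisation of~$U$ only rescales~$\mu$. By the symmetries of the lattice, we may assume that $p=(a,b)$ with $a\ge b\ge0$.

If~$z$ has vorticity~$\omega$, then $\widetilde B(U,z)$ has vorticity $U\cdot\nabla(1+\alpha\Delta^{-1})\omega$. Hence $\phi=\nabla^\perp f$ satisfies~\eqref{5.2} if
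$$
(1+\alpha\Delta^{-1})(U\cdot\nabla f)=\mu f.
$$
Let $q=(-b,a-1)$ and $d=p_1q_2-p_2q_1>0$. We seek $f=\sum_{n\in\Z}f_ne^{i(q+np)\cdot x}$. With $s=2\mu/d$, the equation becomes
\begin{equation}\label{5.3}
sf_n=\rho_n(f_{n+1}-f_{n-1}),\qquad\rho_n=1-\frac{\alpha}{|q+np|^2}.
\end{equation}
We have $|q+np|^2-\alpha=|q|^2-2nb+(n^2-1)\alpha$. It follows that $\rho_0<0$ and $0<\rho_n<1$ for $n\ne0,1$. Moreover, $\rho_1$ has the sign of $(a-1)^2+(b-1)^2-1$.

\smallskip
{\it Step 2: The half-line problem}. Let $\{\tau_n\}_{n\ge1}$ be a bounded sequence with $\tau_n\ge1$, and let $\Re s>0$. Consider the system
\begin{equation}\label{5.4}
s\tau_ng_n=g_{n-1}-g_{n+1}\quad(n\ge1),\qquad g_0=1.
\end{equation}
It has the form $(s\tau+S)g=\delta_1$ in $\ell^2$, where~$S$ is bounded and skew-symmetric. So it has a unique solution in~$\ell^2$, holomorphic in~$s$, and $|g_1|\le1/\Re s$. Multiplying by~$\bar g_n$ and summing, we get
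\begin{equation}\label{5.5}
\Re s\sum_{j\ge n}\tau_j|g_j|^2=\Re(g_{n-1}\bar g_n)\qquad\mbox{for $n\ge1$}.
\end{equation}
The tails $t_n=\sum_{j\ge n}|g_j|^2$ therefore satisfy $(1+2\Re s)\,t_{n+1}\le t_{n-1}$. Thus~$g$ decays exponentially, and the function~$f$ constructed below is smooth.

\smallskip
{\it Step 3: The case $a\ge2$}. Here $\rho_1\ge0$. For real $s>0$, let~$g^\pm$ solve~\eqref{5.4} with $\tau_n=1/\rho_{\pm n}$. If $\rho_1=0$, we take $g_n^+=0$ for $n\ge1$ instead. Put $f_0=1$, and $f_{-n}=g_n^-$, $f_n=(-1)^ng_n^+$ for $n\ge1$. Then~\eqref{5.3} holds for $n\ne0$, and for $n=0$ it reads
\begin{equation}\label{5.6}
|\rho_0|\,(g_1^++g_1^-)/s=1.
\end{equation}
The left-hand side is continuous and tends to zero as $s\to\infty$. By~\eqref{5.5}, it is at least $|\rho_0|\,\|g^-\|_{\ell^2}^2$. This norm tends to infinity as $s\to0$. Otherwise a weak limit would be an~$\ell^2$ solution of~\eqref{5.4} with $s=0$, whereas any solution for $s=0$ has $g_{2n}=1$. Hence~\eqref{5.6} has a positive root.

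\smallskip
{\it Step 4: The case $p=(1,1)$}. Here $\rho_0=\rho_1=-1$, $\rho_{-1}=3/5$, and $\rho_{1+n}=\rho_{-n}$. Let~$g$ solve~\eqref{5.4} with $\tau_n=1/\rho_{-n}$. Put $f_{-n}=g_n$ and $f_{1+n}=-i(-1)^ng_n$ for $n\ge0$. Then~\eqref{5.3} holds if
$$
s=\Phi(s):=i+g_1(s).
$$
By~\eqref{5.5}, $\Phi$ maps the right half-plane into itself. Suppose that it has no fixed point. Wolff's theorem (see Chapter~5 in~\cite{Sha93}) then gives one of two alternatives: either $\Re\Phi(s)\ge\Re s$ for all~$s$, or there is $y\in\R$ such that
$$
\frac{|\Phi(s)-iy|^2}{\Re\Phi(s)}\le\frac{|s-iy|^2}{\Re s}\qquad\mbox{for all $s$}.
$$
The first contradicts $|g_1|\le1/\Re s$. In the second, take $s=iy+t$ with $t>0$. We get $|\Phi(s)-iy|\le t$, and~\eqref{5.5} gives $\sum_{n\ge1}\tau_n|g_n|^2\le1$. Letting $t\to0$, we obtain an~$\ell^2$ solution of~\eqref{5.4} with $s=iy$, $g_1=i(y-1)$, and $|g_1|^2\le3/5$. In particular, $|y|<2$.

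For such~$y$, the characteristic equation $r^2+iyr-1=0$ has two distinct roots of modulus one. Since $\sum_n|\tau_n-1|<\infty$, the products of the transfer matrices of~\eqref{5.4} and their inverses are bounded. So no solution with $g_0=1$ tends to zero. This contradiction shows that~$\Phi$ has a fixed point.
\end{proof}

\end{document}
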